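# Optimal Local Density Inequalities in Dimensions 8 and 24

Claude

*Autonomous unpublished manuscript*

**Abstract:** A local density inequality bounds the density of sphere packings by means of a score, computed at each sphere from the spheres within a fixed distance. It is optimal if the bound is exact. Lagarias left open whether optimal local inequalities exist beyond dimension three. We construct them in dimensions 8 and 24. Our score is a weighted average of the volumes of Voronoi cells, as Fejes Tóth once proposed for the Kepler conjecture. We deduce that the Voronoi cells of any saturated packing in these dimensions can be grouped into clusters of bounded size, none denser than the $E_8$ or Leech packing.

**Contents:** 1. Introduction, 2. The Score, 3. Quasi-regular Vertices, 4. Reapportioning the Excess, 5. Defects, 6. Clusters, 7. Estimates.

## Section 1. Introduction

The $E_8$ and Leech lattices give the densest sphere packings in dimensions 8 and 24 [V], [CKMRV]. The proofs are global. They apply the Fourier bound of Cohn and Elkies [CE] to a function $f$ that couples spheres at all distances. No function of compact support can take its place. On a line through the origin, its Fourier transform would have exponential type, and hence $O(r)$ zeros in $[0,r]$, whereas a sharp bound requires a zero at every $\sqrt{2j}$ with $j\ge2$.

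The solutions in low dimensions are local. In the plane it suffices to examine one Voronoi cell. In three dimensions Fejes Tóth proposed averaging the volumes of nearby cells [FT]. Hales introduced a *score*, which adds to the local density terms that cancel between neighbors, and which treats nearly regular and distorted pieces differently [H1]. A score of this kind, found with Ferguson, proves the Kepler conjecture [H2].

Lagarias gave a general definition of such *local density inequalities*, and left open the existence of optimal ones in higher dimensions [L]. In dimension four the natural candidate is the 24-cell conjecture, the subject of the recent preprint [BBMB]. In dimensions 8 and 24, Rogers's bound for a single cell [R] exceeds the true density by about 1% and 27%. Inequalities of growing range approach the true density, but to our knowledge none of finite range was known to attain it in any dimension above four. The closest result is the stability theorem of Böröczky, Radchenko, and Ramos [BRR], which describes most of a nearly optimal packing. A local inequality must hold at every sphere of every saturated packing.

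Throughout, $n$ is 8 or 24, and $\Lambda$ is the $E_8$ or Leech lattice, with covolume 1. Its minimal distance $d$ is $\sqrt2$ or $2$. A *packing* is a set $X\subset\mathbb R^n$ whose points, called *vertices*, have mutual distances at least $d$. Adding vertices cannot lower the density, so all packings are assumed to be *saturated*: every point of space is within $d$ of a vertex.

The Voronoi cell $V(v)$ of a vertex then lies in the ball $B(v,2)$ and is determined by the vertices in $B(v,4)$. Its *excess* is
$$e(v)=\operatorname{vol}V(v)-1.$$
The excess is bounded, and it is at least $-1$. Let $P$ be the Voronoi cell of $\Lambda$ at the origin.

**Theorem 1.** *There are a constant $R_0$ and a rule that assigns weights $\omega(v,w)\ge0$ to the pairs of vertices of every saturated packing, with the following properties.*

*(a) For every $w$, we have $\sum_v\omega(v,w)=1$.*

*(b) The weight $\omega(v,w)$ vanishes if $|v-w|>R_0$. It depends only on the part of the packing in $B(v,R_0)$, and it is invariant under isometries.*

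*(c) The score*
$$\sigma(v)=\sum_w\omega(v,w)\bigl(1-\operatorname{vol}V(w)\bigr)$$
*is at most $0$ at every vertex, with equality if and only if $V(v)$ is congruent to $P$.*

Summing (c) over a ball $B_N$ of radius $N$, and using (a) and (b), gives
$$|X\cap B_N|\le\operatorname{vol}B_N+O(N^{n-1}).$$
The lattice $\Lambda$ attains the resulting density bound. Thus Theorem 1 is an optimal local density inequality in the sense of [L].

**Theorem 2.** *There is a constant $R_1$ such that the vertices of every saturated packing can be partitioned into clusters of diameter at most $R_1$, in each of which the average volume of the Voronoi cells is at least $1$. Equality holds only for a single cell congruent to $P$.*

The proof uses the functions of [V] and [CKMRV], so it is not a new proof of those theorems. The constants $R_0$ and $R_1$ come from a compactness argument and are not computed. We do not decide whether a single cell can have volume less than $1$.

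The argument runs as follows. Where the packing is close to a copy of $\Lambda$, the excess of a cell is at least a multiple of its distortion. Elsewhere we rewrite the Fourier bound as an identity for each cell. The identity contains a definite gain near every defect, together with transfers of volume between cells. The transfers have infinite range, but each one vanishes on the lattice, so the distortion can pay for them. The gain at the defects then leaves room to cut off the range.

Besides the score of [H1], we borrow several ideas. Charging long-range errors to strain and defects comes from Theil [T] and Flatley and Theil [FlT]. Lemma 3.2 is in the spirit of [CJKT]. The use of even lattices in Lemma 5.1 follows [CE], and the ball-growing argument of Section 6 goes back to Awerbuch [A].

We write $\langle x\rangle=1+|x|$. The letters $C$ and $c$ denote positive constants that never depend on the packing. A *copy* of $\Lambda$ is its image under an isometry. One lemma of Section 4 is proved in Section 7, using no results other than those of Section 3.

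## Section 2. The Score

Call a vertex $v$ *small* if $e(v)\le0$ and $V(v)$ is not congruent to $P$. Small vertices will borrow volume from their surroundings.

The rule has two parameters $\lambda,R\ge1$. Set
$$\psi(x)=(1+|x|/\lambda)^{-n-1}.$$
Let $\psi_R$ equal $\psi$ on $B(0,R)$ and $0$ elsewhere, and set
$$Z_R(w)=\max\Bigl(1,\sum_{x\text{ small}}\psi_R(w-x)\Bigr).$$
Let $\kappa(w)=1$ if $w$ is small, and $\kappa(w)=1-1/R$ otherwise. If $v$ is small, define
$$\omega(v,w)=\kappa(w)\,\psi_R(w-v)/Z_R(w).$$
If $v$ is not small, define $\omega(v,w)=0$ for $w\ne v$, and
$$\omega(v,v)=1-\sum_{x\text{ small}}\omega(x,v).$$

**Lemma 2.1.** *These weights are nonnegative and satisfy (a) and (b), with $R_0=2R+4$. They satisfy (c) at every vertex that is not small.*

**Proof:** If $w$ is small, the sum in $Z_R(w)$ contains the term $\psi_R(0)=1$, and (a) follows. If $w$ is not small, (a) holds by definition, and $\omega(w,w)\ge1/R$. In that case $\sigma(w)=-\omega(w,w)e(w)$, which gives (c). Finally, (b) holds because smallness is determined within distance $4$. ∎

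Theorem 1 is therefore reduced to the following statement.

**Proposition 2.2.** *There are $\lambda$, $R$, and $\gamma>0$ such that $\sigma(v)\le-\gamma$ at every small vertex of every packing.*

The proof has three steps.

1. A vertex whose surroundings are close to the lattice is not small (Section 3).
2. The excess of a cell is a sum of nonnegative terms, transfers, and a small error (Section 4).
3. In a slowly varying average, the nonnegative terms outweigh the rest (Section 5).

## Section 3. Quasi-regular Vertices

Let $F=\{z\in\Lambda:0<|z|^2<2d^2\}$. For $n=8$ this is the shell of norm $2$. For $n=24$ it consists of the shells of norms $4$ and $6$. We use the following standard facts [CS].

- **(L1)** $\Lambda$ is generated by its minimal vectors. Up to isometry, it is the only even unimodular lattice in $\mathbb R^n$ with minimal distance at least $d$.
- **(L2)** $P\subset B(0,d/\sqrt2)$. The facets of $P$ lie on the bisectors between $0$ and the vectors of $F$, one for each vector.
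- **(L3)** The automorphism group of $\Lambda$ is transitive on each shell of $F$. The stabilizer of $z\in F$, which is $W(E_7)$, $Co_2$, or $Co_3$, acts irreducibly on $z^\perp$. Each $z\in F$ is at distance $d$ from some minimal vector, and from some vector of its own shell.
- **(L4)** If $z\in\Lambda$ has norm $2d^2$, the vectors of that norm congruent to $z$ modulo $2\Lambda$ form an orthogonal frame $\pm2e_1,\dots,\pm2e_n$. Consequently all $\pm e_i\pm e_j$, with $i\ne j$, are minimal vectors.
- **(L5)** For $n=24$, in coordinates scaled by $1/\sqrt8$, the minimal vectors have the shapes $(\pm4^2,0^{22})$, $(\pm2^8,0^{16})$, and $(\pm3,\pm1^{23})$. Every vector of the first shape occurs.

For $z\in F$, let $A(z)$ be the set of minimal vectors $a$ such that $z-a$ is also minimal.

**Lemma 3.1.** *The set $A(z)$ spans $\mathbb R^n$.*

**Proof:** The set is nonempty and is preserved by $a\mapsto z-a$, so its span contains $z$. The span is larger than the line through $z$, and it is invariant under the stabilizer of $z$. Apply (L3). ∎

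A *contact* is a pair of points of $F\cup\{0\}$ at distance $d$. For a map $u:F\cup\{0\}\to\mathbb R^n$ with $u(0)=0$, define the *stretch* of a pair by
$$s(y,z)=(u(y)-u(z))\cdot(y-z).$$

**Lemma 3.2.** *If every contact has stretch zero, then $u$ is the restriction of a skew-symmetric linear map.*

**Proof:** In a parallelogram, the stretches of the two diagonals have the same sum as those of the four sides. We use this to show that $s(a,b)=0$ for minimal vectors at an angle of $60^\circ$, $120^\circ$, $180^\circ$, or $90^\circ$.

The first case is the hypothesis. For the second, use the parallelogram $0,a,a+b,b$. For the third, take $a'\in A(a)$ and consider the hexagon $\pm a,\pm a',\pm(a-a')$. Any two of its three long diagonals are the diagonals of a rectangle whose sides have stretch zero. The three stretches have pairwise sums zero, so they vanish.

For the fourth case, (L4) lets us write $a=e_1+e_2$ and $b=e_1-e_2$. Any two of the three pairs $e_1\pm e_j$, for $j=2,3,4$, are the diagonals of a square of contacts. The same argument applies.

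Since $u(a)\cdot a=0$, in all these cases we obtain
$$u(a)\cdot b+u(b)\cdot a=0.\tag{3.2.1}$$
Let $D$ be the set of all minimal vectors if $n=8$, and the set of those of the first shape if $n=24$. Then $D$ spans $\mathbb R^n$, and (3.2.1) holds for all $a,b\in D$. It follows that $u$ agrees on $D$ with a skew-symmetric linear map. Subtract this map, so that $u=0$ on $D$. This finishes the case $n=8$.

Let $n=24$, and let $a$ be another minimal vector. By (3.2.1), $u(a)$ is orthogonal to $a$ and to every $b\in D$ for which $a\cdot b$ is even. If $a$ has the second shape, this includes all $b$ supported inside, or outside, the support of $a$. These vectors span $\mathbb R^{24}$.

If $a$ has the third shape, reverse coordinate axes so that $a=(-3,1^{23})/\sqrt8$. Then $a\cdot b$ is even for all $b\in D$ with coordinate sum zero. These vectors span a hyperplane that does not contain $a$. In both cases $u(a)=0$.

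Finally, if $z$ has norm $6$, then $u(z)$ is orthogonal to $A(z)$, and so it vanishes by Lemma 3.1. ∎

Let $L$ be a copy of $\Lambda$. The *gap* between $X$ and $L$ on a ball $B$ is the least $t$ such that every point of $X\cap B$ is within $t$ of $L$, and every point of $L\cap B$ is within $t$ of $X$. The gap is never more than $2$.

Fix $\epsilon>0$, small enough in terms of $n$ for the proofs of Lemmas 3.3 and 7.1. A vertex $v$ is *quasi-regular* if some copy through $v$ has gap at most $\epsilon$ on $B(v,5)$. Otherwise $v$ is a *defect*.

**Lemma 3.3.** *If $v$ is quasi-regular, then $e(v)\ge0$, and $v$ is not small. Moreover, there is a copy $L_v$ through $v$, with gap at most $C\epsilon$ on $B(v,5)$, such that each point of $L_v$ at distance $d$ from $v$ is within $Ce(v)$ of $X$.*

**Proof:** Place $v$ at the origin. Each point $z$ of the given copy in $B(0,5)$ has a nearest vertex $z+u(z)$. Keeping this correspondence, rotate the copy so as to minimize $\sum_{z\in F}|u(z)|^2$. The rotation is within $C\epsilon$ of the identity. Call the result $L_v$, and choose coordinates in which $L_v=\Lambda$. Set
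$$\eta=\max_{z\in F}|u(z)|\le C\epsilon.$$
We will show that $e(v)\ge c\eta$.

By minimality, $u|_F$ is orthogonal to the restrictions of the skew-symmetric maps. Lemma 3.2 therefore gives $\eta\le C\sum|s(y,z)|$, summed over the contacts. Because $X$ is a packing, every contact has $s(y,z)\ge-2\eta^2$.

For a shell $S\subset F$, set $m_S=\sum_{z\in S}u(z)\cdot z$. The total stretch of the contacts within $S$ is
$$\sum_{z\in S}u(z)\cdot\sum_{y\in S,\ |y-z|=d}(z-y).$$
By (L3), the inner sum is a multiple of $z$, with the same factor throughout $S$. The factor is positive because $z\cdot(z-y)=d^2/2$. Hence $m_S\ge-C\eta^2$.

In the same way, the total stretch of all contacts is a fixed linear combination of the $m_S$. Hence $\eta\le C\sum_S|m_S|+C\eta^2$. For any fixed positive numbers $\alpha_S$, it follows that
$$\sum_S\alpha_Sm_S\ge c\eta-C\eta^2.\tag{3.3.1}$$

Let $P'$ be the polytope cut out by the bisectors of the vertices $z+u(z)$, for $z\in F$. At a point $x$ of the facet of $P$ belonging to $z$, the bisector moves outward by
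$$u(z)\cdot(z-x)/|z|+O(\eta^2).$$
This facet is symmetric about $z/2$. The directions in which the boundaries of $P$ and $P'$ belong to different $z$ have measure $O(\eta)$, and the radial functions differ everywhere by $O(\eta)$. Thus
$$\operatorname{vol}P'=1+\sum_S\alpha_Sm_S+O(\eta^2),\tag{3.3.2}$$
where $\alpha_S$ is the area of the facet of any $z\in S$, divided by $2|z|$. Also, $P'$ lies in the ball of radius $d/\sqrt2+C\eta$.

The only other vertices whose bisectors can meet this ball have the form $z+u$, with $|z|^2=2d^2$ and $|u|\le C\epsilon$. We claim that $|z+u|\ge|z|-C\eta$. This is clear if $u\cdot z\ge0$. Otherwise, write $z=2e_1$ as in (L4). The packing condition against the vertices near $e_1\pm e_j$ gives
$$|u\cdot e_j|\le u\cdot e_1+C\eta+C|u|^2\qquad(j\ge2).$$
Since $u\cdot e_1<0$, this forces $|u|\le C\eta$, and the claim follows.

Each such bisector therefore removes from the ball a cap of height $O(\eta)$, whose volume is $O(\eta^2)$. With (3.3.1) and (3.3.2), this gives $e(v)\ge c\eta$ when $\epsilon$ is small. If $e(v)=0$, then $\eta=0$, nothing is removed, and $V(v)=P$. ∎

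Define the *distortion* of a vertex by
$$\delta(v)=\begin{cases}e(v),&\text{if }v\text{ is quasi-regular},\\ 1,&\text{if }v\text{ is a defect}.\end{cases}$$
Set $M=3n+3$, and
$$\Delta(v)=\sum_w\langle v-w\rangle^{-M}\delta(w).$$
Both functions are nonnegative and bounded.

## Section 4. Reapportioning the Excess

We use the Fourier transform $\hat f(\xi)=\int f(x)e^{-2\pi i\,x\cdot\xi}\,dx$. The following result is proved in [V] for $n=8$ and in [CKMRV] for $n=24$.

*There is a real radial Schwartz function $f$ such that $f(0)=\hat f(0)=1$, $\hat f\ge0$ everywhere, and $f(x)\le0$ for $|x|\ge d$. If $|x|\ge d$ and $f(x)=0$, then $|x|^2$ is an even integer.*

Call a real radial Schwartz function $h$ *balanced* if $\hat h$ vanishes on $\Lambda\setminus\{0\}$. Poisson summation over $\Lambda$ shows that $f$ is balanced. It also shows that a balanced function satisfies
$$\sum_{y\in L}h(x-y)=\int h\tag{4.0}$$
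for every copy $L$ and every $x$. Set
$$\|h\|=\sup_x\,\langle x\rangle^{M+n+3}\bigl(|h(x)|+|\nabla h(x)|\bigr).$$

Fix a radial Schwartz function $b\ge0$ with $\int b=1/2$, whose Fourier transform is supported in a ball of radius less than $1$ on which $\hat f\ge1/2$. A multiple of the square of the transform of a narrow bump function will do. Then $b$ is balanced, and $\hat b^2\le\hat f$.

**Lemma 4.1.** *There are balanced functions $g$ and $k$, with $\|k\|$ as small as we please, such that*
$$f=b*b+g*g+k.$$

**Proof:** Let $G=\hat f-\hat b^2\ge0$. Choose a smooth radial function $W$ with simple zeros on the spheres through the nonzero vectors of $\Lambda$, and no other zeros. Since $G$ vanishes to second order on these spheres, $H=G/W^2$ is smooth and nonnegative.

Let $\theta$ be a smooth radial function of compact support, equal to $1$ near the origin, and set $\theta_j(\xi)=\theta(\xi/j)$. For $\beta>0$, define
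$$\hat g=\theta_jW\sqrt{H+\beta},\qquad \hat k=(1-\theta_j^2)G-\beta\theta_j^2W^2.$$
Then $\hat g^2+\hat k=G$, and both functions are balanced. Taking $j$ large and then $\beta$ small makes $\hat k$, and hence $k$, arbitrarily small in the Schwartz topology. ∎

Let $\nu_v$ be the unit mass at $v$ minus Lebesgue measure on $V(v)$, and let $\nu=\sum_v\nu_v$. Thus
$$(h*\nu)(x)=\sum_wh(x-w)-\int h.$$
Define the *penalty* of a vertex by
$$p(v)=\sum_{w\ne v}|f(v-w)|+\int_{V(v)}(b*\nu)^2.$$
It does not depend on the choice of $g$ and $k$. Define the *transfers* $t(v,w)$ by
$$\begin{aligned}
t_0(v,w)&=\int_{V(v)}f(x-w)\,dx-\int_{V(w)}f(x-v)\,dx,\\
q(v,w)&=\sum_{h\in\{b,g\}}\int_{V(w)}(h*\nu)(h*\nu_v),\\
t(v,w)&=t_0(v,w)+q(v,w)-q(w,v).
\end{aligned}$$
Note that $t(w,v)=-t(v,w)$.

**Lemma 4.2.** *At every vertex,*
$$e(v)=p(v)+\int_{V(v)}(g*\nu)^2+\int(k*\nu)\,d\nu_v+\sum_wt(v,w).$$

**Proof:** All sums converge absolutely, because the kernels are Schwartz functions. From $f(0)=\int f=1$, we obtain
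$$(f*\nu)(v)=\sum_{w\ne v}f(v-w),\qquad \int_{V(v)}f*\nu=\sum_wt_0(v,w)-e(v).$$
Subtracting, and using $f(v-w)\le0$, gives
$$e(v)=\sum_{w\ne v}|f(v-w)|+\int(f*\nu)\,d\nu_v+\sum_wt_0(v,w).$$
Now insert $f=b*b+g*g+k$ in the middle term. Since $b$ and $g$ are even, their contribution is $\sum_wq(v,w)$. On the other hand,
$$\sum_wq(w,v)=\int_{V(v)}\bigl((b*\nu)^2+(g*\nu)^2\bigr).$$
The identity follows. ∎

**Lemma 4.3.** *(a) If $h$ is balanced and $x\in V(v)$, then $|(h*\nu)(x)|\le C\|h\|\Delta(v)$.*

*(b) For all vertices $v$ and $w$, we have $|t_0(v,w)|\le C\langle v-w\rangle^{-M}\Delta(v)$.*

The proof is given in Section 7. Since $h*\nu_v$ decays rapidly away from $v$, the lemma implies
$$\Bigl|\int(k*\nu)\,d\nu_v\Bigr|\le C\|k\|\Delta(v),\qquad |t(v,w)|\le C_g\langle v-w\rangle^{-M}\bigl(\Delta(v)+\Delta(w)\bigr).\tag{4.4}$$
Here and below, only the constants written $C_g$ depend on $g$.

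## Section 5. Defects

**Lemma 5.1.** *There are $\rho$ and $c_1>0$ such that every defect $v$ satisfies*
$$\sum_{|w-v|\le\rho}p(w)\ge c_1.$$

**Proof:** If not, there are packings $X_j$ with a defect at the origin and total penalty less than $1/j$ in $B(0,j)$. A subsequence converges locally to a set $Y$ that contains $0$ and has minimal distance at least $d$. In the limit, $f(y-y')=0$ for distinct points of $Y$, and
$$\sum_{y\in Y}b(x-y)=\int b\qquad\text{for all }x.\tag{5.1.1}$$

All squared distances in $Y$ are therefore even integers, so $Y$ generates an even lattice $\Gamma$. Integrating (5.1.1) over large balls shows that $Y$ has one point per unit volume. Hence $\Gamma$ has full rank and covolume at most $1$. Being integral, it is unimodular.

Since $\hat b$ is supported in the open unit ball, Poisson summation shows that (5.1.1) also holds with $\Gamma$ in place of $Y$. As $b$ is nonnegative and not identically zero, $Y=\Gamma$. By (L1), $Y$ is a copy of $\Lambda$. But then the origin is quasi-regular in $X_j$ for large $j$, a contradiction. ∎

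Say that a function $\phi:X\to(0,\infty)$ *varies slowly* if it is summable and
$$\phi(v)\le(1+|v-w|/\lambda)^{2n+2}\phi(w)\qquad\text{for all }v,w.$$

**Proposition 5.2.** *There are $\lambda\ge1$ and $c_2>0$ such that every slowly varying $\phi$ satisfies*
$$\sum_v\phi(v)e(v)\ge c_2\sum_{v\text{ a defect}}\phi(v).$$

**Proof:** Denote the sums on the left and right by $E$ and $N$. For any $\lambda\ge1$, we have $\phi(v)\le\langle v-w\rangle^{2n+2}\phi(w)$. Lemma 5.1 and the choice of $M$ then give
$$\sum\phi\,p\ge c_3N,\qquad \sum\phi\,\Delta\le C\sum\phi\,\delta,$$
with constants independent of $\lambda$, $g$, and $k$. We also have
$$|\phi(v)-\phi(w)|\le\frac C\lambda\langle v-w\rangle^{2n+2}\min(\phi(v),\phi(w)).$$
By antisymmetry and (4.4),
$$\Bigl|\sum_{v,w}\phi(v)t(v,w)\Bigr|=\frac12\Bigl|\sum_{v,w}(\phi(v)-\phi(w))\,t(v,w)\Bigr|\le\frac{C_g}\lambda\sum\phi\,\Delta.$$
Multiply the identity of Lemma 4.2 by $\phi(v)$ and sum. Dropping the nonnegative term in $g$ gives
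$$E\ge c_3N-\tau\sum\phi\,\delta,\qquad \tau=C\|k\|+C_g/\lambda.$$
Choose first $g$ and $k$, and then $\lambda$, so that $\tau\le\min(1,c_3/4)$.

We have $\delta=e$ at quasi-regular vertices, and $\delta\le e+2$ at defects. Hence $\sum\phi\,\delta\le E+2N$, and
$$(1+\tau)E\ge(c_3-2\tau)N.$$
The proposition follows with $c_2=c_3/4$. ∎

**Proof (2.2):** Fix this $\lambda$. Set
$$Z(w)=\max\Bigl(1,\sum_{x\text{ small}}\psi(w-x)\Bigr).$$
Then $1\le Z\le C$. For a small vertex $v$, set $\phi_v(w)=\psi(w-v)/Z(w)$.

When $w$ is replaced by $w'$, the numerator and the denominator each change by a factor of at most $(1+|w-w'|/\lambda)^{n+1}$. So $\phi_v$ varies slowly. By Lemma 3.3, $v$ is a defect, and Proposition 5.2 gives
$$\sum_w\phi_v(w)e(w)\ge c_2/Z(v)\ge2\gamma$$
for a constant $\gamma>0$.

For any $x$, the sum of $\psi(w-x)$ over the vertices with $|w-x|>R$ is at most $C/R$. Thus $|Z-Z_R|\le C/R$, and
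$$\sum_w|\omega(v,w)-\phi_v(w)|\le C/R.$$
The excess is bounded, so $\sigma(v)\le-2\gamma+C/R$. Choose $R$ with $C/R\le\gamma$. This proves Proposition 2.2, and with it Theorem 1. ∎

## Section 6. Clusters

For a set $I$ of small vertices, let $J(I)$ be the set of vertices within $2R$ of $I$ that are not small.

**Lemma 6.1.** *If $I$ is finite, the total excess of $I\cup J(I)$ is at least $\gamma|I|$.*

**Proof:** Add the inequalities $\sum_w\omega(v,w)e(w)\ge\gamma$ over the small vertices $v$ within $R$ of $I$. There are at least $|I|$ of them. In the sum, each $e(w)$ has a coefficient in $[0,1]$. The coefficient is $1$ for $w\in I$, and it is $0$ if $w$ is farther than $2R$ from $I$.

Discard the terms of the small vertices outside $I$, which are nonpositive. Raise to $1$ the coefficients of the vertices in $J(I)$, whose excess is nonnegative. Neither operation decreases the sum. ∎

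**Proof of Theorem 2:** Enumerate the small vertices, and form the clusters one at a time. Let $x$ be the first small vertex not yet used, and let $I_j$ be the set of unused small vertices in $B(x,4Rj)$. We have $|I_0|=1$ and $|I_j|\le C(1+j)^n$. So there is a $j$, at most a constant $j_0$, such that
$$|I_{j+1}|\le(1+\gamma/2)|I_j|.$$
Take $I_{j+1}\cup J(I_j)$ as the next cluster. Its diameter is at most $8R(j_0+1)$. By Lemma 6.1 and the bound $e\ge-1$, its total excess is at least $\gamma|I_j|/2>0$.

Every small vertex that remains is farther than $4R$ from $I_j$. Later clusters are therefore disjoint from this one, and every small vertex is eventually used. Each vertex left over is not small and forms a cluster by itself. Its excess is positive unless its cell is congruent to $P$. ∎

## Section 7. Estimates

It remains to prove Lemma 4.3. For a quasi-regular vertex $v$, let $L_v$ be the copy of Lemma 3.3. For a defect, let $L_v$ be any copy through $v$. Set $\Lambda_v=L_v-v$.

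**Lemma 7.1.** *Let $w$ be quasi-regular, let $a$ be a minimal vector of $\Lambda_w$, and let $w'$ be the vertex nearest to $w+a$. If $w'$ is quasi-regular, there is an orthogonal map $T$ with $T\Lambda_w=\Lambda_{w'}$ and*
$$|T-\mathrm{Id}|\le C(e(w)+e(w')).$$

**Proof:** Let $y$ be a minimal vector of $\Lambda_w$. The vertex nearest to $w+a+y$ is at distance $d+O(\epsilon)$ from $w'$. It therefore lies within $C\epsilon$ of $w'+y'$ for a unique minimal vector $y'$ of $\Lambda_{w'}$, and $|y'-y|\le C\epsilon$.

Inner products in both lattices are integers, so $y\mapsto y'$ preserves them when $\epsilon$ is small. This map is then a bijection between the minimal vectors, and it extends to an orthogonal map $T$. By (L1), $T\Lambda_w=\Lambda_{w'}$.

If $a+y$ is also minimal, Lemma 3.3 at $w$ and at $w'$ gives the sharper bound $|y'-y|\le C(e(w)+e(w'))$. These vectors $y$ span $\mathbb R^n$, by Lemma 3.1. ∎

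**Lemma 7.2.** *For every vertex $v$ and every $r\ge1$, the gap between $X$ and $L_v$ on $B(v,r)$ is at most $Cr^{M+2}\Delta(v)$.*

**Proof:** By (L1), there is a constant $K$ such that every $y\in L_v\cap B(v,r+2)$ has the form $v+a_1+\dots+a_m$, with $m\le Kr$ and each $a_i$ minimal in $\Lambda_v$. Let $\delta^*$ be the largest distortion in $B(v,3Kr)$. Since $\delta^*\le Cr^M\Delta(v)$, it suffices to bound the gap by $Cr^2\delta^*$.

The gap is at most $2$, so we may assume that $r^2\delta^*$ is less than a small constant. In particular, every vertex in $B(v,3Kr)$ is quasi-regular.

Start with $w_0=v$ and $T_0=\mathrm{Id}$. Let $w_i$ be the vertex nearest to $w_{i-1}+T_{i-1}a_i$. It lies within $C\delta^*$ of that point, and it stays in $B(v,3Kr)$. Lemma 7.1 gives, inductively, orthogonal maps $T_i$ with
$$T_i\Lambda_v=\Lambda_{w_i},\qquad |T_i-\mathrm{Id}|\le Ci\delta^*.$$
Adding the errors gives $|w_m-y|\le Cr^2\delta^*$.

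Conversely, a vertex $w\in B(v,r)$ is within $d/\sqrt2$ of some such $y$, by (L2). The vertex $w_m$ found for this $y$ is at distance less than $d$ from $w$, so it equals $w$. ∎

**Proof (4.3):** (a) By (4.0),
$$(h*\nu)(x)=\sum_{w\in X}h(x-w)-\sum_{y\in L_v}h(x-y).$$
Match $w$ with $y$ when $|w-y|<1/2$. Each point has at most one partner. By Lemma 7.2 and the bound on $\nabla h$, a matched pair contributes at most
$$C\|h\|\langle w-v\rangle^{-n-1}\Delta(v).$$
If a point $z$ of either set is unmatched, Lemma 7.2 gives $1\le C\langle z-v\rangle^{M+2}\Delta(v)$. The bound on $h$ then gives the same estimate for its contribution. Summing proves (a).

(b) The substitution $x\mapsto v+w-x$ in the second integral of $t_0$ gives
$$|t_0(v,w)|\le\sup_{|x-v|\le2}|f(x-w)|\cdot\operatorname{vol}\bigl((V(v)-v)\,\triangle\,(w-V(w))\bigr).$$
Let $\zeta$ be the gap between $X$ and $L_v$ on $B(v,|v-w|+5)$, and let $P_v$ be the Voronoi cell of $\Lambda_v$ at the origin.

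If $\zeta$ is small, the bisectors defining $V(v)-v$ and $V(w)-w$ are within $O(\zeta)$ of those of $\Lambda_v$. Both cells then lie between $(1-C\zeta)P_v$ and $(1+C\zeta)P_v$. Since $P_v=-P_v$, the symmetric difference has volume at most $C\zeta$. If $\zeta$ is not small, this bound is trivial.

By Lemma 7.2, $\zeta\le C\langle v-w\rangle^{M+2}\Delta(v)$. The rapid decay of $f$ gives (b). ∎
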